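# THE LARGEST MINOR OF A MATRIX IS HARD TO APPROXIMATE WITHIN ANY SIMPLY EXPONENTIAL FACTOR

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that, unless NP ⊂ BPP, no polynomial time algorithm approximates the largest $k\times k$ minor of an integer matrix within a factor $2^{O(k)}$. The reduction uses Barvinok's analysis of the determinant estimator for the permanent. We also determine the correct order of approximation. A factor $2^{O(k)}k^{k/2}$ is attainable in deterministic polynomial time, and under the Exponential Time Hypothesis a factor $k^{(1/2-\epsilon)k}$ is not.

## 1. Introduction

How well can one find the largest minor of a given order in a rectangular matrix? If only columns have to be selected, a simply exponential factor is attainable. We show that this is no longer so when both rows and columns have to be selected, and that the threshold is $k^{(1/2+o(1))k}$.

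**(1.1) The largest minor.** Let $A_{S,T}$ denote the submatrix of $A$ with rows $S$ and columns $T$, and let

$$\mu_k(A)=\max_{|S|=|T|=k}|\det A_{S,T}|.$$

An algorithm *approximates $\mu_k$ within a factor $\rho$* if it outputs a number between $\mu_k(A)/\rho$ and $\mu_k(A)$. These quantities appear in the determinant lower bound for hereditary discrepancy [18] and in low-rank approximation [15].

For matrices with exactly $k$ rows, Nikolov [19] obtained a factor $2^{O(k)}$, and a factor $c^k$ is NP-hard for some $c>1$ [10]. Nikolov raised the problem of approximation for arbitrary $k$ (see [2]). Anari and Vuong [2] obtained a factor $k^{O(k)}$ by local search. To our knowledge, the gap between $2^{\Omega(k)}$ and $k^{O(k)}$ has remained open.

The analogous gap for determinant maximization under matroid constraints was recently closed in favor of simply exponential algorithms [6], [23], [24]. These algorithms apply to our problem, since the $k\times k$ minors of $A$ are the maximal minors of $[\,I\mid A\,]$ that use exactly $k$ columns of $A$. The resulting factor, however, is exponential in the number of rows of $A$.

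**(1.2) Determinants and permanents.** Barvinok [7] proved that if the entries of a $k\times k$ matrix $(w_{ij})$ are multiplied by independent Gaussian variables, then the squared determinant is likely to be within a factor $2^{O(k)}$ of $\operatorname{per}(w_{ij}^2)$. His idea is that the squared determinant is a positive semidefinite quadratic form in each row, so that revealing a row lowers the expected logarithm of its conditional mean by at most a constant. We use this idea to build hard instances: it places a large determinant on any regular pattern that a reduction may produce.

Section 2 states the results. Sections 3 and 4 develop the tools, and Section 5 contains the proofs. Section 6 gives a consequence for determinantal point processes and notes what remains open.

## 2. Main Results

**(2.1) Theorem.** *For every $C>1$ there is a randomized algorithm, running in expected polynomial time, which transforms a 3-CNF formula into an integer matrix $A$, an integer $k$ and a rational $\tau>0$, such that always:*

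(2.1.1) *if the formula is satisfiable, then $\mu_k(A)^2\ge\tau$;*

(2.1.2) *otherwise, $\mu_k(A)^2<C^{-2k}\tau$.*

*Hence a polynomial time approximation of $\mu_k$ within $C^k$ implies* NP = ZPP *if it is deterministic, and* NP ⊂ BPP *if it is randomized.*

By [17], the Exponential Time Hypothesis (ETH) is equivalent to the following statement: for some $\gamma>0$, satisfiability of 3-CNF formulas with $N$ occurrences of literals cannot be decided in deterministic time $O(2^{\gamma N})$.

**(2.2) Theorem.** *Assume ETH and let $\epsilon>0$. No deterministic polynomial time algorithm approximates $\mu_k$ within $k^{(1/2-\epsilon)k}$, even for matrices with entries $0,\pm1$. The same is true if the running time may be multiplied by an arbitrary function of $k$.*

Our algorithm uses Nikolov's theorem [19]: for an absolute constant $C_0$, one can find in deterministic polynomial time a principal $j\times j$ minor of a rational positive semidefinite matrix that is within a factor $C_0^j$ of the largest one.

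Let $R$ be a set of at most $k$ rows and let $j\le|R|$. Apply this theorem to choose a $j$-set $T$ approximately maximizing

$$\det (A_{R,T}^*A_{R,T})=\sum_{S\subset R,\ |S|=j}(\det A_{S,T})^2,$$

and then a $j$-set $S\subset R$ approximately maximizing $(\det A_{S,T})^2$. The result is within a factor $C_1^k$, where $C_1=\sqrt2\,C_0$, of the largest $j\times j$ minor with rows in $R$. We call this a *one-sided search*. It applies equally to a set of columns.

**(2.3) Algorithm for finding a large minor.**

**Input:** An integer matrix $A$ and an integer $1\le k\le\operatorname{rank}A$.

**Output:** A $k\times k$ submatrix $A_{S,T}$.

**Algorithm:** Start with $S=T=\emptyset$ and $\lambda=\max|a_{ij}|$. The *value* of a pair $(S,T)$ is $\lambda^{k-|S|}|\det A_{S,T}|$, where the empty determinant is 1. While $|S|<k$, form the following candidates:

a) all pairs obtained by adding one row and one column;

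b) for each $0\le j\le|S|$, the results of the one-sided searches with rows in $S$ and with columns in $T$.

If some candidate has at least twice the current value, move to it. Otherwise, halve $\lambda$.

**(2.4) Theorem.** *Algorithm 2.3 runs in deterministic polynomial time, and its output satisfies*

$$\mu_k(A)\le 2^{O(k)}k^{k/2}\,|\det A_{S,T}|.$$

**(2.5) Relation to earlier methods.** In both reductions, rows and columns are possible answers to local questions about a formula. A satisfying assignment selects one answer per question, and signs are chosen to make the resulting minor large. The difficulty is that an arbitrary minor may select many answers to the same question. We control this through the linear dependencies among such answers.

Section 3 is Barvinok's argument [7], with the cube in place of the Gaussian measure. For Theorem 2.2 the pattern is complete, so a Hadamard matrix supplies the signs. That proof borrows consistency of polynomials on intersecting flats from Raz and Safra [22], algebraic encodings of routing networks from [20] and [9], and vector-valued encodings from [16]. The use of long walks to analyze very weak agreement is due to Dinur and Manurangsi [11]. Here we need it with many answers per question. Algorithm 2.3 combines local search, as in [2] and [15], with Nikolov's algorithm.

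## 3. Quadratic Forms on the Cube

**(3.1) Lemma.** *Let $\xi$ be uniformly distributed in $[-1,1]^k$ and let $q\neq0$ be a positive semidefinite quadratic form. Then $\mathbf E\ln q(\xi)\ge\ln\mathbf E\,q(\xi)-2$.*

*Proof.* By Ball's theorem [5], every hyperplane section of the unit cube has volume at most $\sqrt2$. So for a unit vector $c$ and $y>0$ we have $\mathbf P(\sqrt2\,|\langle c,\xi\rangle|\le y)\le y$. It follows that $\mathbf E\ln\langle c,\xi\rangle^2\ge-2-\ln2$.

Scale $q$ to have trace 1, so that $\mathbf E\,q=1/3$. Then $q$ is a convex combination of such forms $\langle c,\xi\rangle^2$. Concavity of the logarithm gives $\mathbf E\ln q\ge-2-\ln 2\ge\ln(1/3)-2$. □

**(3.2) Theorem.** *Let $(w_{uv})$ be a $k\times k$ non-negative integer matrix with all row and column sums equal to $D\geq 1$. In expected polynomial time one can find signs $\varepsilon_{uv}=\pm1$ such that*

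$$\big(\det(\varepsilon_{uv}w_{uv})\big)^2\ge(10^{-4}D)^k.$$

*Proof.* The permanent of a doubly stochastic $k\times k$ matrix is at least $k!/k^k$ [12]. Hence

$$p:=\operatorname{per}(w_{uv}^2)\ge\operatorname{per}(w_{uv})\ge(D/e)^k,$$

and $p\ge1$ because $p$ is an integer.

Let $\xi_{uv}$ be independent and uniform in $[-1,1]$. Let $F_j$ be the conditional expectation of $(\det(\xi_{uv}w_{uv}))^2$ given the first $j$ rows of $\xi$. Expanding the determinant gives $F_0=3^{-k}p$. As a function of the $j$-th row, $F_j$ is an average of squares of linear forms, and its mean is $F_{j-1}$. Applying Lemma 3.1 for $j=1,\dots,k$, we see that $Z=\ln(F_k/F_0)$ satisfies $\mathbf EZ\ge-2k$.

Also $\mathbf E\max(Z,0)\le\mathbf Ee^Z=1$, so $\mathbf E\max(-Z,0)\le3k$. By Markov's inequality, $F_k\ge e^{-6k}3^{-k}p$ with probability at least $1/2$.

Sampling only polynomially many binary digits of each $\xi_{uv}$ changes the determinant by at most $e^{-10k}$, so its square is still at least $e^{-8k}p$. The absolute value of the determinant is convex in each entry. We can therefore replace the $\xi_{uv}$, one at a time, by $\pm1$ without decreasing it. Since $e^9<10^4$, the required bound holds with probability at least $1/2$. We check the bound and repeat if necessary. □

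## 4. Polynomials on Hyperplanes

This section is needed only for Theorem 2.2.

**(4.1) Notation.** Fix an integer $\ell\ge2$, and let $r=2\ell+1$ and $m=2r+3$. Let $b$ be a power of 2, sufficiently large in terms of $\ell$. Implied constants depend only on $\ell$. Put

$$d=4mb,\qquad Q=3(d+1)^m,\qquad k=b^{4\ell m},\qquad h=k^{2/\ell}=b^{8m},\qquad q=k^{2r+4}.$$

Let $\mathbb F$ be the field with $q$ elements and let $H\subset\mathbb F$ be an additive subgroup of order $b$. Then $H^m$ has dimension $t=m\log_2b$ over $\mathbb F_2$. Let $E$ consist of $0$ and an $\mathbb F_2$-basis of $H^m$. Degree means total degree. Recall that a polynomial of degree less than $q$ vanishing on a hyperplane is divisible by the affine form defining that hyperplane.

**(4.2) Lemma.** *There are affine hyperplanes $L_v=\{\lambda_v=0\}\subset\mathbb F^m$, $v\in[k]$, with the following properties.*

(4.2.1) *The linear parts of any three forms $\lambda_v$ are linearly independent.*

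(4.2.2) *Let $|V|\le r+2$ and $\Lambda=\bigcap_{v\in V}(L_v+e_v)$, where $e_v\in E$. Let $g$ be a polynomial of degree at most $d$ that is non-zero at some point of $\Lambda$. Then there do not exist $Q$ pairwise disjoint sets $W\subset[k]$, each of size at most $r$, such that $g$ vanishes on $\Lambda\cap\bigcap_{v\in W}L_v$.*

*Proof.* Choose the affine forms independently and uniformly. Then (4.2.1) fails with probability at most $3k^3q^{2-m}<1/2$.

If (4.2.2) fails, at least $Q'=Q-r-2$ of the sets $W$ avoid $V$. Fix $V$, the shifts $e_v$, the polynomial $g$ and $Q'$ such sets, and condition on the forms indexed by $V$. Suppose $g$ is non-zero somewhere on $\Lambda$. Since $\dim\Lambda\ge r+1$, the Schwartz–Zippel lemma shows that $g$ is non-zero at $q^{r+1}/2$ or more points of $\Lambda$.

For a given $W$, the events that these points lie in $\bigcap_{v\in W}L_v$ are pairwise independent, each of probability at least $q^{-r}$. By Chebyshev's inequality, the probability that none occurs is at most $2/q$. Disjoint sets $W$ give independent events.

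There are at most $k^{2r+4}=q$ choices of $V$ with its shifts, at most $q^{(d+1)^m}$ polynomials, and at most $k^{r+1}/2$ choices of each $W$. So (4.2.2) fails with probability at most

$$q^{1+(d+1)^m}\,(k^{r+1}/q)^{Q'}\le q^{1+(d+1)^m-Q'/2}<1/2. \qquad\square$$

**(4.3) Systems and labels.** Fix such hyperplanes and let $U_v=L_v+E$, a union of parallel hyperplanes.

A *system* is a finite family of polynomials $\Gamma(z,(w_e)_{e\in E})$ in $z\in\mathbb F^m$ and $w_e\in\mathbb F^s$, of degree at most $d$ in $z$ and at most 3 in the variables $w$. A *solution* is a polynomial map $P:\mathbb F^m\to\mathbb F^s$ of degree at most $d$ such that

$$(4.3.1)\qquad \Gamma\big(z,(P(z+e))_{e\in E}\big)=0$$

for all $z$ and all $\Gamma$ in the system.

A *label* $\alpha$ consists of an index $u(\alpha)\in[k]$ and a map $\alpha:U_{u(\alpha)}\to\mathbb F^s$. The map must be polynomial of degree at most $d$ on each $L_{u(\alpha)}+e$, and must satisfy (4.3.1), in place of $P$, for all $z\in L_{u(\alpha)}$.

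Labels $\alpha,\beta$ *agree over* $V\subset[k]$ if they coincide on

$$U_{u(\alpha)}\cap U_{u(\beta)}\cap\bigcap_{v\in V}U_v.$$

They are *consistent* if they agree over $\emptyset$. Agreement over a set implies agreement over all its supersets. Distinct labels with the same index are inconsistent.

**(4.4) Lemma.**

(4.4.1) *Suppose $\alpha,\beta$ do not agree over $V$, where $|V|\le r$. Then there do not exist $Q$ pairwise disjoint sets $W$, each of size at most $r$, such that they agree over $V\cup W$.*

(4.4.2) *Among the inclusion-minimal sets over which two given labels agree, at most $(r+1)!\,Q^r$ have size at most $r$.*

(4.4.3) *If there are $Q$ distinct pairwise consistent labels, then the system has a solution.*

*Proof.* Choose a point $z$ witnessing the disagreement over $V$. For each $v\in V\cup\{u(\alpha),u(\beta)\}$ choose $e_v\in E$ with $z\in L_v+e_v$. Both labels are polynomial on the intersection $\Lambda$ of these hyperplanes. Applying (4.2.2) to a coordinate of $\alpha-\beta$ that is non-zero at $z$ proves (4.4.1).

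By the sunflower lemma [13], among more than $j!\,Q^j$ sets of size $j$ there are $Q$ sets $V\cup W_i$, where $V,W_1,\dots,W_Q$ are pairwise disjoint and the $W_i$ are non-empty. If these are minimal sets of agreement, the labels do not agree over $V$, contrary to (4.4.1). Summing over $j\le r$ proves (4.4.2).

For (4.4.3), the labels have distinct indices. Renumber so that they are $\alpha_1,\dots,\alpha_Q$ with $u(\alpha_j)=j$. For $j\le d+1$ we construct $P_j$ of degree at most $d$ that coincides with $\alpha_i$ on $L_i$ for all $i\le j$. Start with $P_0=0$. On $L_j$, the difference $\alpha_j-P_{j-1}$ vanishes on the hyperplanes $L_j\cap L_i$, $i<j$, which are distinct by (4.2.1). So on $L_j$ it equals $\lambda_1\cdots\lambda_{j-1}R$ for a polynomial map $R$ of degree at most $d-j+1$. Put $P_j=P_{j-1}+\lambda_1\cdots\lambda_{j-1}R$.

Let $P=P_{d+1}$. For $j>d+1$ and $e\in E$, the difference $\alpha_j-P$ vanishes on $d+1$ distinct hyperplanes of $L_j+e$, and hence on all of $L_j+e$. Thus $\alpha_j=P$ on $U_j$. The left side of (4.3.1) has degree at most $4d$ and vanishes on $Q-d-1>4d$ hyperplanes $L_j$. It is therefore zero. □

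The next theorem is the main estimate of this section. For sets $S,T$ of labels, let $I(S,T)$ be the number of pairs $(\alpha,v)\in S\times[k]$ such that $\alpha$ is consistent with some $\beta\in T$ of index $v$.

**(4.5) Theorem.** *If the system has no solution and $|S|=|T|=k$, then $I(S,T)<2kh$.*

*Proof.* Suppose that $I=I(S,T)\ge2kh$. For each counted pair $(\alpha,v)$ choose one witness $\beta$, and place $\alpha$ in a set $G_\beta$. Let $\deg\alpha$ be the number of these sets containing $\alpha$. Then $\sum_\alpha\deg\alpha=\sum_\beta|G_\beta|=I$.

*Step 1: weighted links.* A *link of color $v$* is a triple $(\alpha,v,\alpha')$, where $\alpha,\alpha'$ are inconsistent members of some $G_\beta$ with $u(\beta)=v$. Both are consistent with $\beta$, so they agree over $\{v\}$.

In each $G_\beta$ take a maximal family of disjoint pairs of labels with equal indices. Give the corresponding links weight 1 in both directions. The remaining $g$ members of $G_\beta$ have distinct indices. If $g\ge h$, give weight $1/g$ to every ordered inconsistent pair of them. By (4.4.3) and Turán's theorem, there are at least $g^2/Q-g\ge g^2/(2Q)$ such pairs. All other links get weight 0.

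The weights are symmetric, and their total is at least

$$\frac{I-kh}{2Q}\ge\frac I{4Q}.$$

The links leaving $\alpha$ with a given color have total weight at most 1, since $\alpha$ lies in at most one $G_\beta$ with $\beta$ of that index. The links from $\alpha$ to labels of a given index other than $u(\alpha)$ have total weight at most $(\deg\alpha)/h$.

Keeping the numbers $\deg\alpha$ fixed, repeatedly delete any label whose remaining outgoing weight is less than $(\deg\alpha+h)/(16Q)$, together with its links. The weight deleted is at most

$$\frac{2(I+kh)}{16Q}\le\frac{3I}{16Q}<\frac I{4Q},$$

so some labels remain. Consider the random walk on them that follows a link with probability proportional to its weight. Put $\theta=16Q/h$. We have shown:

(4.5.1) In a step from $\alpha$, each color has probability at most $\theta$. Each index other than $u(\alpha)$ is the index of the next label with probability at most $\theta$.

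*Step 2: disagreements survive.* Run the walk from its stationary distribution, proportional to outgoing weight, to obtain

$$\alpha_0,v_1,\alpha_1,\dots,v_\ell,\alpha_\ell.$$

Let $V_j=\{u(\alpha_0),\dots,u(\alpha_\ell)\}\cup\{v_i:i\ne j\}$. We claim that $\alpha_{j-1},\alpha_j$ agree over $V_j$ with probability at most $4\ell Q\theta$.

Condition on the $j$-th link. By reversibility, the parts of the walk before and after it are independent walks starting from its endpoints. Reveal the other links one at a time, moving outwards. Let $V$ consist of $u(\alpha_{j-1})$, $u(\alpha_j)$, and the colors and indices of the other links revealed so far. Initially $\alpha_{j-1},\alpha_j$ do not agree over $V$.

Suppose they still do not. Call a set $W\subset[k]\setminus V$ with $|W|\le2$ *fatal* if they agree over $V\cup W$. The union of a maximal disjoint family of fatal sets meets every fatal set, and by (4.4.1) it has fewer than $2Q$ elements. The next step starts from a label whose index lies in $V$. By (4.5.1), its color or its new index belongs to this union with probability at most $4Q\theta$. Summing over the steps proves the claim.

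Since $4\ell^2Q\theta=O(b^{-6m})$, the following event has probability at least $1/2$:

(4.5.2) For every $j$, the labels $\alpha_{j-1},\alpha_j$ do not agree over $V_j$.

*Step 3: counting color sequences.* Assume (4.5.2). On $\bigcap_{v\in V_j}U_v$ we have $\alpha_0=\dots=\alpha_{j-1}$ and $\alpha_j=\dots=\alpha_\ell$. Hence $\alpha_0,\alpha_\ell$ do not agree over any $V_j$. They do agree over the set of all indices and colors of the walk, which has at most $r$ elements. Take a minimal subset of this set over which they agree. It is contained in no $V_j$, so it contains every $v_j$.

Given $\alpha_0$, there are at most $k$ possibilities for $\alpha_\ell$. By (4.4.2), the event (4.5.2) therefore confines $(v_1,\dots,v_\ell)$ to a list, depending only on $\alpha_0$, of at most $k\,(r+1)!\,Q^rr^\ell$ sequences. By (4.5.1), each sequence has conditional probability at most $\theta^\ell$. Since $h^\ell=k^2$, we get

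$$\frac12\le k\,(r+1)!\,Q^rr^\ell\theta^\ell=O\big(Q^{3\ell+1}/k\big)=O\big(b^{m(1-\ell)}\big).$$

This is false for large $b$. □

**(4.6) Corollary.** *Let $(\varepsilon_{uv})$ be a Hadamard matrix of order $k$, which exists because $k$ is a power of 2. Define a matrix $A$, with rows and columns indexed by labels, by*

$$A_{\alpha\beta}=\begin{cases}\varepsilon_{u(\alpha)u(\beta)}&\text{if $\alpha,\beta$ are consistent,}\\0&\text{otherwise.}\end{cases}$$

*If the system has a solution, then $\mu_k(A)\ge k^{k/2}$. Otherwise, every $k\times k$ minor has absolute value at most $(2k^{2/\ell})^k$.*

*Proof.* The restrictions of a solution to $U_1,\dots,U_k$ select the submatrix $(\varepsilon_{uv})$.

Suppose there is no solution, and let $|S|=|T|=k$. A *key* is a triple $(u,v,c)$, where $c$ is a map $U_u\cap U_v\to\mathbb F^s$. A row holds this key if it has index $u$ and restricts to $c$. A column holds it if it has index $v$ and restricts to $c$. A row and a column share exactly one key if they are consistent, and none otherwise.

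Keep only the keys held both in $S$ and in $T$. Then $A_{S,T}=XGY^*$, where $X,Y$ are the incidence matrices of $S,T$ with these keys, and $G$ is diagonal with entries $\varepsilon_{uv}$. The squared Frobenius norms of $X$ and $Y$ are $I(S,T)$ and $I(T,S)$. By Theorem 4.5, the singular values of $A_{S,T}$ sum to at most $\|X\|_F\|Y\|_F<2kh$. Their product is therefore at most $(2h)^k$. □

## 5. Proof of the Main Results

**(5.1) Label Cover.** An instance consists of a bipartite graph on $X\cup Y$, alphabets $\Sigma,\Sigma'$, and a map $\pi_{xy}:\Sigma\to\Sigma'$ for each edge $x\sim y$. All vertices in $X$ have degree $\Delta$, and all vertices in $Y$ have degree $\Delta'$. An assignment $a_x\in\Sigma$, $c_y\in\Sigma'$ satisfies the edge $xy$ if $\pi_{xy}(a_x)=c_y$.

We use the following consequence of the PCP theorem [4] and parallel repetition [21]; see [14] for regularity. For every $\delta>0$, there is a polynomial time reduction from 3-SAT to such instances, with degrees and alphabet sizes bounded in terms of $\delta$. For a satisfiable formula, some assignment satisfies every edge. For an unsatisfiable formula, every assignment satisfies at most a fraction $\delta^2$ of the edges.

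**(5.2) Proof of Theorem 2.1.** Choose $0<\delta<1/3$ with $3\sqrt\delta<10^{-4}C^{-2}$, and apply (5.1). Choose a constant $n\ge2$ with $n^2|\Sigma|e^{-2\delta^2n}\le1/2$. Taking disjoint copies of the instance, we may assume that $|X|$ is large enough that

$$(5.2.1)\qquad e^{-2\delta^2n}+\frac{n^2\Delta\Delta'}{|X|}\le\frac1{n^2|\Sigma|}.$$

Put $M=|X|^n$, $k=M|Y|$ and $D=n\Delta M$. Form $k$ *row groups* by taking $|Y|$ copies of each tuple $(x_1,\dots,x_n)\in X^n$. Form $k$ *column groups* by taking $M$ copies of each $y\in Y$.

For a row group $u$ of type $(x_1,\dots,x_n)$ and a column group $v$ of type $y$, let

$$w_{uv}=|\{i:x_i\sim y\}|.$$

Every row sum is $D$. Every column sum is $|Y|n\Delta'|X|^{n-1}$, which also equals $D$ because $|Y|\Delta'=|X|\Delta$. Let $\varepsilon_{uv}$ be the signs supplied by Theorem 3.2, and let $\tau=(10^{-4}D)^k$.

The rows of $A$ are the pairs $(u,a)$ with $a\in\Sigma^n$, and the columns are the pairs $(v,c)$ with $c\in\Sigma'$. Set

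$$(5.2.2)\qquad A_{(u,a),(v,c)}=\varepsilon_{uv}\sum_{i=1}^n\mathbf 1\big[x_i\sim y\text{ and }\pi_{x_iy}(a_i)=c\big].$$

This matrix has polynomial size. An assignment satisfying every edge selects one row or column from each group, and the selected submatrix is $(\varepsilon_{uv}w_{uv})$. This proves (2.1.1).

Now suppose that the formula is unsatisfiable, and let $A_{S,T}$ be a non-singular $k\times k$ submatrix. Let $Mp(y,c)$ be the number of columns $(v,c)\in T$ with $v$ of type $y$. Then $0\le p(y,c)\le1$ and $\sum_{y,c}p(y,c)=|Y|$. Define

$$\phi(x)=\max_{a\in\Sigma}\frac1\Delta\sum_{y\sim x}p\big(y,\pi_{xy}(a)\big)\in[0,1].$$

We claim that the average $\bar\phi$ of $\phi$ is at most $2\delta$. Call $y$ heavy if $\sum_cp(y,c)>1/\delta$. At most a fraction $\delta$ of the vertices of $Y$ are heavy, and by regularity they meet at most a fraction $\delta$ of the edges. Give each $x$ a maximizing symbol. Give each non-heavy $y$ a random symbol, equal to $c$ with probability at least $\delta p(y,c)$. The expected fraction of satisfied edges is at least $\delta(\bar\phi-\delta)$. It is also at most $\delta^2$, which proves the claim.

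Call a row group *good* if $x_1,\dots,x_n$ have pairwise disjoint neighborhoods and $\sum_i\phi(x_i)\le3\delta n$. Call it *bad* otherwise. By Hoeffding's inequality and a union bound, the fraction of bad groups is at most the left side of (5.2.1).

The $i$-th summand of (5.2.2) depends on $a$ only through $a_i$. So the rows of one group span a space of dimension at most $n|\Sigma|$. Since the rows in $S$ are linearly independent, at most

$$n|\Sigma|\cdot\frac k{n^2|\Sigma|}=\frac kn$$

of them lie in bad groups.

A row in a good group has entries $0,\pm1$, and its restriction to $T$ has squared norm

$$M\sum_{i=1}^n\sum_{y\sim x_i}p\big(y,\pi_{x_iy}(a_i)\big)\le M\Delta\sum_{i=1}^n\phi(x_i)\le3\delta D.$$

Any row has squared norm at most $\sum_vw_{uv}^2\le nD$. By Hadamard's inequality, together with $n\ge2$ and $n^{1/n}<3/2$,

$$(\det A_{S,T})^2\le(3\delta)^{k-k/n}\,n^{k/n}D^k\le(3\sqrt\delta\,D)^k<C^{-2k}\tau.$$

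This proves (2.1.2). □

**(5.3) Proof of Theorem 2.2.** Fix $\ell\ge\max(2,4/\epsilon)$ and use the notation of (4.1). The constant $b$ will be chosen last. The hyperplanes of Lemma 4.2 do not depend on the formula, so they can be built into the reduction.

Consider a formula with exactly three literals per clause and with $N\ge b^m$ occurrences of literals. Choose a power of two $N'$ with $N\le b^mN'\le2N$. Place the occurrences at distinct *positions* in $H^m\times[N']$. Let $\sigma$ be a permutation of the positions that cycles through the occurrences of each variable, and let $\pi$ cycle through the three positions of each clause. Both fix the unused positions. At a used position $p$, let $\chi(p)\in\{0,1\}$ be the value of the variable that makes the literal true.

The formula is satisfiable if and only if some $\mathbb F$-valued function $f$ on the positions satisfies

$$(5.3.1)\qquad f\circ\sigma=f,\qquad\prod_{j=0}^2\big(f(\pi^jp)-\chi(\pi^jp)\big)=0\quad\text{at every used }p.$$

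Indeed, a variable with a value outside $\{0,1\}$ makes no factor vanish and can be set arbitrarily.

By Beneš's theorem [8], every permutation of $\{0,1\}^n$ is a product of $2n-1$ permutations which alter only the coordinates $1,2,\dots,n,\dots,2,1$, respectively. Apply this to the positions, listing the $t$ binary coordinates of $H^m$ first, and merge the middle factors. Each of $\sigma,\pi,\pi^2$ becomes a product $\rho_1\circ\dots\circ\rho_{2t+1}$, where

$$\rho_j(z,i)\in(z+E)\times[N'].$$

For each of the three products introduce unknown functions $f_j$, with $f_0=f$, and the equations $f_j=f_{j-1}\circ\rho_j$. Replace $f\circ\sigma$, $f\circ\pi$ and $f\circ\pi^2$ in (5.3.1) by the corresponding functions $f_{2t+1}$.

Regard each function on positions as $N'$ functions of $z\in H^m$. We now have $O(tN')$ unknown functions and $O(tN')$ equations, required at every $z\in H^m$. Each equation is at most cubic in the values at the points $z+e$, $e\in E$, with coefficients depending on $z$.

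Interpolate the coefficients by polynomials of degree less than $b$ in each variable. If the unknown functions are interpolated likewise, each equation says that a polynomial of degree at most $4mb=d$ vanishes on $H^m$. By polynomial division (see [1]), this holds exactly when that polynomial equals

$$\sum_{i=1}^m g_i(z)\prod_{c\in H}(z_i-c)$$

for some $g_i$ of degree at most $d$. Add these $g_i$, for each equation, to the unknowns. We obtain a system in the sense of (4.3), with $s=O(tN')$. A satisfying assignment gives a solution by interpolation. Conversely, restricting any solution to $H^m$ gives (5.3.1).

A label is specified by its index and at most

$$(t+1)\,s\,(d+1)^{m-1}\log_2q=O\Big(\frac{N\log^3b}{b}\Big)$$

bits. For fixed $b$, we can thus list all labels and construct the matrix of Corollary 4.6 in time $2^{O(N\log^3b/b)}$ times a polynomial in $N$. If there are fewer than $k$ labels, the formula is unsatisfiable.

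Otherwise, apply the supposed approximation algorithm. For a satisfiable formula its output is at least $k^{\epsilon k}$. For an unsatisfiable formula it is at most $(2k^{\epsilon/2})^k$, which is smaller when $b$ is large. Since $k$ does not depend on $N$, any function of $k$ in the running time is a constant. Given $\gamma>0$, a sufficiently large $b$ therefore lets us decide satisfiability in time $O(2^{\gamma N})$, contrary to ETH. □

**(5.4) Proof of Theorem 2.4.** Consider a moment at which $\lambda$ is about to be halved. Put $A'=A/\lambda$, $B=A'_{S,T}$ and $\beta=|\det B|>0$, so that the current value is $\lambda^k\beta$. Let $K=2C_1^k$.

No candidate of type b) doubles the value. Hence every minor of $A'$ with rows in $S$, or with columns in $T$, has absolute value at most $K\beta$. Write

$$A'=UBV+Z,\qquad U=A'_{\bullet,T}B^{-1},\qquad V=B^{-1}A'_{S,\bullet}.$$

Each entry of $Z$ is either zero or, up to sign, a minor of type a) divided by $\det B$. So $|Z_{ij}|\le2$.

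The rows $S$ of $U$ form an identity matrix. Every non-zero minor of $U$ is therefore, up to sign, a minor of order $|S|$, which is a minor of $A'$ with columns $T$ divided by $\det B$. Thus all minors of $U$, and likewise of $V$, are at most $K$ in absolute value. By the Cauchy–Binet formula, all minors of $UBV$, including the empty one, are at most $4^kK^3\beta$ in absolute value.

A $k\times k$ minor of $UBV+Z$ is a signed sum of at most $4^k$ products of a minor of $UBV$ and a complementary minor of $Z$. By Hadamard's inequality, the latter is at most $(2\sqrt k)^k$. Consequently,

$$(5.4.1)\qquad\mu_k(A)\le32^kK^3\,k^{k/2}\cdot\lambda^k\beta.$$

The first iteration halves $\lambda$. The last halving lowers the value by a factor of at most $2^k$, and later moves only increase it. The final value is $|\det A_{S,T}|$, so (5.4.1) gives the asserted bound.

It remains to bound the running time. At a halving we have $|S|<\operatorname{rank}A$, so some candidate of type a) has a non-zero integer determinant. Since it does not double the value, $\lambda>1/(2|\det A_{S,T}|)$. Hence $|\ln\lambda|$ stays polynomially bounded in the input size, and so does the absolute value of the logarithm of the current value. There are thus polynomially many halvings, with polynomially many moves after each. □

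## 6. Remarks

**(6.1) Nonsymmetric determinantal point processes.** Finding the most likely $n$-element set in such a process means maximizing a principal $n\times n$ minor of a matrix $L$ with $L+L^*$ positive semidefinite. Anari and Vuong [3] obtained a factor $n^{O(n)}$, whereas $2^{O(n)}$ is attainable for symmetric $L$ [19]. Take

$$L=\begin{pmatrix}0&A\\-A^*&0\end{pmatrix},\qquad n=2k.$$

The principal minor indexed by $S\sqcup T$ equals $(\det A_{S,T})^2$ if $|S|=|T|$, and is zero otherwise. So Theorem 2.1 excludes a factor $2^{O(n)}$ unless NP ⊂ BPP, and Theorem 2.2 excludes a factor $n^{(1/2-\epsilon)n}$ under ETH. Under ETH, the bound of [3] is therefore optimal up to the constant in the exponent.

**(6.2) What remains open.** The sharp exponent in Theorem 2.2 relies on ETH, and we do not know whether it follows from P ≠ NP. Our results also concern a prescribed order $k$. They do not decide whether the determinant lower bound $\max_k\mu_k(A)^{1/k}$ of [18] can be approximated within a constant factor, since in our instances that maximum may be attained at a different order.
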